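\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A counterexample to Gardner's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to a conjecture of Gardner, bounded measurable subsets of $\R^n$ that are equidecomposable under an amenable group of isometries are also equidecomposable with measurable pieces, if arbitrary isometries may be used. Kun showed that the original group does not always suffice. We disprove the conjecture in every dimension, with compact sets that are equidecomposable by translations.
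\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a set of bijections of $\R^n$. Two sets $A,B\subseteq\R^n$ are $G$-{\it equidecomposable} if $A$ can be partitioned into finitely many pieces whose images under suitable elements of $G$ partition $B$. We speak of a {\it measurable} equidecomposition when the pieces are Lebesgue measurable. See Tomkowicz and Wagon \cite{TW} for background. By the Banach--Tarski paradox, measurable sets that are equidecomposable by isometries can have different volumes, so in general the pieces cannot be made measurable. Amenable groups do not produce such paradoxes, and Gardner expected that for them there is no other obstruction.

\begin{conj}\cite{G}
If two bounded measurable subsets of $\R^n$ are equidecomposable under an amenable group of isometries, then they have a measurable equidecomposition by isometries of $\R^n$.
\end{conj}

The motivating example is Laczkovich's circle squaring by translations \cite{Lsquaring}. There the pieces can indeed be measurable, as shown by Grabowski, M\'ath\'e and Pikhurko \cite{GMP}, and even Borel, as shown by Marks and Unger \cite{MU}. Cie\'sla and Sabok \cite{CS} proved a version of the conjecture for free probability measure preserving actions of finitely generated abelian groups, assuming that the two sets are uniformly distributed along the orbits. Bowen, Kun and Sabok \cite{BKS2} determined the finitely generated amenable groups for which this uniform version holds.

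In the negative direction, Laczkovich \cite{Lmatching} found two intervals that are equidecomposable by four isometries, but not measurably so by the same four. Kun \cite{K} proved that the whole group generated by these isometries does not suffice either. This is the result closest to ours. It leaves the conjecture open, since the two intervals are translates of each other. We show that the conjecture is false.

\begin{theorem}\label{main}
For every $n\geq1$ there are compact sets $A,B\subset\R^n$ of positive measure with the following properties.
\begin{enumerate}
\item $A$ and $B$ are equidecomposable by $36$ translations, all parallel to the first coordinate axis.
\item $A$ and $B$ have no measurable equidecomposition, even if nullsets may be discarded and all volume preserving affine maps may be used.
\item The union of two disjoint translates of $A$ and the union of two disjoint translates of $B$ are equidecomposable by translations with Borel pieces.
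\end{enumerate}
\end{theorem}

We have not tried to minimize the number of translations. By (2) and (3), the cancellation law fails for Borel and for measurable equidecomposability under the full isometry group of $\R^n$; see \cite{GL,Lcancel} for earlier failures of this law. Placed in a large generic torus, the example also shows that uniform distribution cannot be omitted in \cite{CS,BKS2}, even for free abelian groups.

Our sets are nowhere dense, and for compact sets this cannot be avoided. The following is a quick consequence of the matching theorem of Bowen, Kun and Sabok \cite{BKS}. For $n\geq3$ it also follows from \cite{GMP2}.

\begin{pro}\label{interior}
Gardner's conjecture holds if one of the two sets has nonempty interior. In particular, it holds for Jordan measurable sets.
\end{pro}

As in \cite{Lmatching,K}, the obstruction is a family of bi-infinite paths that cannot be oriented measurably. The difficulty is that further isometries may create edges between different paths, and then the obstruction can disappear. We build infinitely many such families, each close to a set of dimension less than $1/4$. We place them so that every finite set of affine maps leaves one family isolated. The idea that an infinite path with finitely many possible steps can have a very small closure goes back to Katznelson \cite{Ka}.

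\section{The proof}

Fix $n\ge1$. We identify $\R$ with the first coordinate axis of $\R^n$, and a vector with the translation by it. Let $\lambda$ denote Lebesgue measure and $\Aff$ the group of affine maps of $\R^n$ with determinant $\pm1$. We often use the following standard fact: if $Z$ has upper box dimension at most $\delta$, then a locally Lipschitz image of a subset of $Z^m\times\R^d$ has Hausdorff dimension at most $m\delta+d$.

A {\it line system} is a Borel graph on a bounded Borel set $V\subset\R^n$ in which every component is a bi-infinite path, called a {\it line}, and only finitely many vectors occur as differences of adjacent vertices. We write $V^t$ for the set of $z\in V$ adjacent to $z+t$. The {\it type} of a vertex is the pair of vectors pointing from it to its neighbors. The system is {\it orientable} if, after deleting lines whose union is null, one can choose a direction on every line in a Borel way. Thus a non-orientable system has positive measure.

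The first lemma is a form of the main proposition of \cite{K}. The proof by flows follows \cite{BKS2}.

\begin{lemma}\label{flow}
Suppose that a line system has a Borel bijection $f$ from its vertices to its edges such that $f(z)$ always lies on the line of $z$, at bounded distance from $z$. Then the system is orientable.
\end{lemma}

\begin{proof}
Given an edge $e$ and an endpoint $z$, cut the line between $z$ and the midpoint of $e$. Let $\varphi(z,e)$ be the number of vertices that $f$ takes from the side of $z$ to the side of $e$, minus the number that it takes in the other direction. The two values of $\varphi$ at any vertex add up to $1$, and so do the two values at any edge. As they are integers, exactly one of the two is positive in each case. Direct $e$ away from $z$ when $\varphi(z,e)>0$. Every edge gets one direction, and one edge leaves every vertex.
\end{proof}

We start the construction with a set of small dimension that contains long paths. Let $\theta\in(0,10^{-5})$ be the positive root of $x^6+10^5x-1$. Its inverse is a root of $x^6-10^5x^5-1$, which is irreducible by Perron's criterion. Hence $\Lambda=\Z[\theta]$ is a dense subring of $\R$ with basis $1,\theta,\dots,\theta^5$, and $\theta$ is a unit in it. Put
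$$\K=\Q(\theta),\qquad \kappa=\theta^5,\qquad E=\{0,\pm1,\pm\theta,\dots,\pm\theta^5\}.$$
The {\it grid} is the graph on $\R$, or on $\R^n$, in which distinct points are adjacent if their difference is in $E$. A set is {\it connected} if it induces a connected subgraph of the grid.

We have $\kappa\in E$ and $\kappa\theta^j=\theta^{j-1}-10^5\theta^j$ for $1\le j\le5$. So there is a connected set $D\subset\Lambda$ containing $\kappa E$ with $|D|\le 12(10^5+1)+1$. Define
$$D_k=D+\kappa D+\dots+\kappa^{k-1}D\quad(k\ge1),\qquad C=\Big\{\sum_{i\geq0}\kappa^id_i: d_i\in D\Big\}.$$
The set $C$ is compact, $D_k\subset C$ and $C=D_k+\kappa^kC$. Since $\kappa<10^{-25}$, the upper box dimension of $C$ is at most
$$\delta=\frac{\log|D|}{\log(1/\kappa)}<\frac14.$$
Choose an integer $M\ge2$ such that $I=(-M,M)$ contains $C$ and $D+\kappa I$. The open sets $U_k=D_k+\kappa^kI\subseteq I$ decrease to $C$, and $U_k\subseteq C+\kappa^kI$.

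\begin{lemma}\label{conn}
If $F\subset\R$ is connected then so is $D_k+\kappa^kF$. Every coset of $\Lambda$ meets $U_k$ in a connected set.
\end{lemma}

\begin{proof}
Note that $\kappa^kE\subseteq D_k$. If $f,f'$ are adjacent, then $D_k+\kappa^kf$ and $D_k+\kappa^kf'$ share the point $\kappa^kf'$. This gives the first statement provided that $D_k$ is connected. That follows by induction, since $D_{k+1}=D_k+\kappa^kD$.

Let $x,x'\in I$ be in the same coset, and write $x'-x$ as a sum of nonzero elements of $E$. Starting at $x$, add a positive term when the current point is negative and a negative term otherwise, as long as terms of both signs remain. Then add the rest. This walk stays in $I$, so cosets meet $I$ in connected sets. As $\kappa$ is a unit,
$$U_k\cap(x+\Lambda)=D_k+\kappa^k\big(I\cap(\kappa^{-k}x+\Lambda)\big),$$
and the first statement applies.
\end{proof}

Next we find a forest in $U_k$ whose branches converge to $C$.

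\begin{lemma}\label{forest}
For every $k_0\ge1$ there are integers $k_0<k_1<\dots$, a conull $\Lambda$-invariant Borel set $\Omega_0\subseteq\R\setminus(C+\Lambda)$, and a Borel map $p$ of $U_{k_0}\cap\Omega_0$ into itself, moving every point to a neighbor in the grid, such that
\begin{enumerate}
\item for every $j\ge0$, every forward orbit enters $U_{k_j}$ and then stays there, and the map $\pi_j$ that takes a point to the first point of its orbit in $U_{k_j}$ is finite-to-one;
\item the forward orbits of two points in the same coset of $\Lambda$ meet.
\end{enumerate}
\end{lemma}

\begin{proof}
We work outside the nullset $C+\Lambda$. Borel actions of $\Z^6$ are hyperfinite by a theorem of Weiss, see \cite{JKL}. So congruence modulo $\Lambda$ is the union of Borel equivalence relations $R_1\subseteq R_2\subseteq\dots$ with finite classes. Enumerate $\Lambda$ as $g_1,g_2,\dots$.

Suppose that $k_j$ is chosen and $p$ is defined outside $U_{k_j}$, so that $\pi_j$ is defined. For $m>k_j$ consider the grid edges in $U_{k_j}\setminus U_m$ with $R_m$-equivalent endpoints. Call the components of this graph on $U_{k_j}\setminus U_m$ {\it blocks}; they are finite. By Lemma~\ref{conn}, two points of $U_{k_j}$ in the same coset are joined by a path in $U_{k_j}$. The path avoids $C$, so it lies in a block when $m$ is large. We can therefore choose $k_{j+1}=m$ so that for all $x\in U_{k_0}$ outside a set of measure $2^{-j}$ the following holds: if $i\le j$ and $x+g_i\in U_{k_0}$, then $\pi_j(x)$ and $\pi_j(x+g_i)$ lie in one block.

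Contract the blocks in the grid on $U_{k_j}$. Every coset meets $U_m$, so every block is at finite distance from $U_m$. For each block choose an edge directed from it to $U_m$ or to a block closer to $U_m$. Choose also a spanning tree of the block, directed towards the initial point of this edge. These choices can be Borel, and they define $p$ on $U_{k_j}\setminus U_{k_{j+1}}$. The forward orbits of the points of a block meet.

By the Borel--Cantelli lemma, (2) holds after removing a null set of cosets. Since $\pi_j$ is a piecewise translation, $\int|\pi_j^{-1}(z)|\,d\lambda(z)=\lambda(U_{k_0})<\infty$. Removing another null set of cosets makes all fibers finite.
\end{proof}

We obtain a non-orientable line system by walking around the trees of this forest, with a twist on every edge. Put
$$C'=C\cup(C+2M),\qquad E'=2M+E+E.$$

\begin{pro}\label{master}
Let $\eps>0$ and let $\Omega'\subseteq\R^n$ be conull. There is a set $X\subset I\times\R^{n-1}$ and a non-orientable line system on the disjoint union of $X$ and $X+2M$ such that
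\begin{enumerate}
\item every vertex is in $\Omega'$ and within $\eps$ of $C'$;
\item every edge joins some $x\in X$ to some $y\in X+2M$ with $y-x\in E'$;
\item if $Z$ is the set of vertices of a given type in $X$, or in $X+2M$, then $\overline Z\setminus Z\subseteq(C'+E)\times\R^{n-1}$.
\end{enumerate}
\end{pro}

\begin{proof}
We may assume that $\Omega'$ is Borel and $\Lambda$-invariant. Take $k_0$ large and a small closed cube $Q\subset\R^{n-1}$ around the origin, so that $U_{k_0}\times Q$ lies within $\eps$ of $C$. (For $n=1$ ignore $Q$.) Let the maps $p$ and $\pi_j$ of Lemma~\ref{forest} act on the first coordinate of
$$Z_0=\Omega'\cap\big((U_{k_0}\cap\Omega_0)\times Q\big).$$
We call $p(x)$ the parent of $x$. Every point lies outside $U_{k_j}\times Q$ for some $j$. Hence $p$ has no periodic points, and every point has finitely many descendants.

First we prune the forest, in order to get (3). We choose compact sets $K_j\subseteq\pi_j(Z_0)$ recursively. The {\it pattern} of $z\in\pi_j(Z_0)$ is the finite set $\pi_j^{-1}(z)-z\subset\Lambda$, where each element $y-z$ is labelled by $\{i<j:\pi_i(y)\in K_i\}$ and, if $y\ne z$, by $p(y)-y$. There are countably many patterns. By inner regularity we can choose $K_j$ to be a finite union of compact sets with constant pattern, such that
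$$\lambda\big(Z_0\setminus\pi_j^{-1}(K_j)\big)<2^{-j-2}\lambda(Z_0).$$
Then $\pi_j^{-1}(K_j)$ is compact and $\pi_j$ is continuous on it. So $Y=\bigcap_{j\ge0}\pi_j^{-1}(K_j)$ is a compact set of positive measure, and every $\pi_j(Y)$ is compact. Let $X=\bigcup_{i\ge0}p^i(Y)$.

Write $x^0=x$ and $x^1=x+2M$. For every $x\in X$, list its children in $X$ as $y_1,\dots,y_m$ in increasing order of the first coordinate, and add the edges
$$x^0y_1^1,\quad y_1^0y_2^1,\quad\dots,\quad y_{m-1}^0y_m^1,\quad y_m^0x^1.$$
If $m=0$, add the edge $x^0x^1$. By induction, the edges added for $x$ and its descendants form a path $P(x)$ from $x^0$ to $x^1$, which passes through both copies of every descendant of $x$ in $X$. The path $P(p(x))$ extends $P(x)$ at both ends. Thus every tree in $X$ gives one line, and we have a line system satisfying (1) and (2).

To check (3), fix $j$ and let $z\in\pi_j(Y)$. Every $y\in\pi_j^{-1}(z)$ satisfies $\pi_i(y)=\pi_i(z)\in K_i$ for $i\ge j$. So the pattern of $z$ determines which points of its fiber are in $Y$, and hence which are in $X$. Now let
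$$X_j=\{x\in X:p(x)\notin U_{k_j}\times Q\}.$$
If $x\in X_j$, then $z=\pi_j(x)\in\pi_j(Y)$, and the children, the parent and the siblings of $x$ all lie in the fiber of $z$. The types of $x^0$ and $x^1$ are therefore determined by $x-z$ and the pattern of $z$. It follows that the points $x\in X_j$ for which $x^0$, or $x^1$, has a given type form a compact set. The rest of $X$ lies in $(U_{k_j}+E)\times Q$. Letting $j\to\infty$ gives (3).

Finally, suppose that the system is orientable. Color $x\in X$ according to whether $P(x)$ is traversed from $x^0$ to $x^1$ or in reverse. This is a measurable $2$-coloring of almost all of $X$, and by construction a child and its parent get different colors. Call $g\in\Lambda$ odd if the sum of its coefficients in the basis $1,\dots,\theta^5$ is odd. If $g$ is odd and $x,x+g\in X$, then by Lemma~\ref{forest}(2) these points are joined in the forest, necessarily by a path of odd length. So no color class meets its translate by $g$. But there are arbitrarily small odd elements, and one of the classes has positive measure. This contradicts Steinhaus's theorem.
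\end{proof}

The lines just constructed run close to each other, so even a few translations from $\Lambda$ may join distant parts of them. We will separate them by using three independent copies of $\Lambda$. Fix $(u_1,u_2,u_3)\in[1,2]^3$ such that
\begin{equation}\label{generic}
c,c'\in C-C,\quad a\in\K^3+c\,\K^3+c'\,\K^3,\quad \sum_{i=1}^3a_iu_i=0\quad\Longrightarrow\quad a=0.
\end{equation}
Almost every triple works. Indeed, a nontrivial relation expresses one $u_i$ in terms of $c,c'$ and the other two. So the exceptional triples are covered by countably many locally Lipschitz images of subsets of $C^4\times\R^2$, and $4\delta+2<3$. Put
$$\Gamma=\sum_{i=1}^3u_i\Lambda,\qquad \Delta=\sum_{i=1}^3u_i\K,\qquad T=\{u_i\theta^j:1\le i\le3,\ 0\le j\le5\}.$$
By \eqref{generic}, every $h\in\Delta$ is $\sum h_iu_i$ for unique {\it coordinates} $h_i\in\K$.

Fix a finite connected set $F\subset\Lambda$ containing $0$ and $\pm E'$. The set $F_k=D_k+\kappa^kF$ is connected and contains $0$ and $\pm\kappa^kE'$. For $k\ge1$ define
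\begin{gather*}
w_k=\kappa^ku_1+\kappa^{2k}u_2+\kappa^{3k}u_3,\\
\Phi_k=u_1F_k\,\cup\,(u_1\kappa^kE'+u_2F_{2k})\,\cup\, u_3F_{3k},\qquad \Sigma_k=\Phi_k+w_kC'.
\end{gather*}
The set $\Sigma_k\subset\Gamma+w_kC$ is compact and has upper box dimension at most $\delta$. As $k\to\infty$, it lies in arbitrarily small neighborhoods of $u_1C\cup u_2C\cup u_3C$. Hence
$$\Sigma^*=u_1C\cup u_2C\cup u_3C\cup\bigcup_{k\ge1}\Sigma_k$$
is compact. It is contained in the nullset
$$\Theta=\{h+\gamma c:h\in\Delta,\ \gamma\in\Gamma,\ c\in C\}\times\R^{n-1},$$
which is invariant under the countable dense group $\Delta^n$ of translations. Call a bounded set $Z$ {\it tame} if $\overline Z\setminus Z$ is contained in a compact subset of $\Theta$. Finite unions and $\Delta^n$-translates of tame sets are tame.

\begin{lemma}\label{diff}
A vector outside $\Delta$ belongs to $\Sigma_k-\Sigma_k$ for at most one $k$.
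\end{lemma}

\begin{proof}
Suppose that $s=\gamma+w_kc=\gamma'+w_lc'$, where $k\ne l$, $\gamma,\gamma'\in\Gamma$ and $c,c'\in C-C$. By \eqref{generic}, both $\kappa^kc-\kappa^lc'$ and $\kappa^{2k}c-\kappa^{2l}c'$ are in $\Lambda$. Since $\kappa^k\neq\kappa^l$, solving for $c$ gives $c\in\K$. Hence $s\in\Delta$.
\end{proof}

All our line systems will lie in the set $\Omega$ of the next lemma. This leaves room to place new systems away from the affine images of the old ones.

\begin{lemma}\label{omega}
There is a conull $\Delta^n$-invariant Borel set $\Omega\subset\R^n$, disjoint from $\Theta$, with the following property. If $Z\subseteq\Omega\cup\Theta$ is compact, $s\in\Aff$ and $k\ge1$, then
$\{t\in\R^n:s(t+\Sigma_k)\cap Z\ne\emptyset\}$
is nowhere dense.
\end{lemma}

\begin{proof}
There is a nullset $N$ that contains a translate of $L\Sigma_k$ for every linear $L\in\Aff$ and every $k$. For $n=1$ take $\Sigma^*\cup-\Sigma^*$. For $n\ge2$ take the union of the integer dilates of a Besicovitch set, that is, of a nullset containing a unit segment in every direction \cite{B}. Let $\Omega_1$ be a conull $\sigma$-compact set disjoint from $N+\Q^n$, and put $\Omega=\bigcap_{h\in\Delta^n}(\Omega_1+h)\setminus\Theta$.

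Let $L$ be the linear part of $s$, and choose $v$ with $v+L\Sigma_k\subseteq N$. The $\sigma$-compact set $\Omega_1-L\Sigma_k$ misses the dense set $v+\Q^n$, so it is meager. The set $\Theta-L\Sigma_k$ is meager too: its first coordinates lie in countably many Lipschitz images of $C^2$, and these are compact nullsets. Hence the compact set $Z-L\Sigma_k$ is nowhere dense. The set in the statement is $s^{-1}(Z-L\Sigma_k)$.
\end{proof}

We can now construct separated lines whose steps belong to the fixed set $\pm T$.

\begin{pro}\label{separated}
For every finite $H\subset\Delta$ there is $k(H)$ such that for every $k\ge k(H)$ and $\eta>0$ there is a non-orientable line system $V\subset\Omega$ with the following properties.
\begin{enumerate}
\item $V$ lies within $\eta$ of $\Sigma_k$.
\item Adjacent vertices differ by an element of $\pm T$, and every $V^t$ is tame.
\item For some constant $K$, any two vertices whose difference is in $H$ lie on the same line, at distance at most $K$ along it.
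\end{enumerate}
\end{pro}

\begin{proof}
Assume that $0\in H$. Choose $k(H)\ge1$ so that $\kappa^{k(H)}(\operatorname{diam}C'+2)$ is less than the absolute value of every nonzero coordinate of every element of $H$. Let $k\ge k(H)$ and $w=w_k$. Choose $0<\eps<\min(1,\eta/w)$ so small that every point of the finite set $w^{-1}(H+\Phi_k-\Phi_k)$ within $2\eps$ of $C'-C'$ belongs to $C'-C'$. Apply Proposition~\ref{master} with this $\eps$ and $\Omega'=w^{-1}\Omega$. We call the vertices and edges of the resulting system {\it old}.

We subdivide the old lines in the space of triples $(z_1,z_2,z_3)\in(\R^n)^3$. Write $[a,b,c]=(\kappa^ka,\kappa^{2k}b,\kappa^{3k}c)$. Below, $x,x'$ denote points of $X$ and $y,y'$ denote points of $X+2M$. To every old vertex and old edge we assign a path of triples, called its {\it segment}. Along a segment, one entry follows a simple path in the grid and the other two are constant.
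\begin{itemize}
\item If $x$ has neighbors $y,y'$, its segment goes from $[y,x,x]$ to $[y',x,x]$, with the first entry moving in $\kappa^kx+F_k$.
\item The segment of an edge $xy$ goes from $[y,x,x]$ to $[y,y,x]$, with the second entry moving in $\kappa^{2k}x+F_{2k}$.
\item If $y$ has neighbors $x,x'$, its segment goes from $[y,y,x]$ to $[y,y,x']$, with the third entry moving in $\kappa^{3k}y+F_{3k}$.
\end{itemize}
Up to translation, we let these paths depend only on the type of the vertex or on the vector $y-x$. Let $V$ be the image of the segments under
$$\sigma(z_1,z_2,z_3)=u_1z_1+u_2z_2+u_3z_3.$$
Every triple on a segment has the form $[v,v,v]+g$, where $v$ is an old vertex, $g\in\Lambda^3$ and $\sigma(g)\in\Phi_k$. Its image is $wv+\sigma(g)$. This gives $V\subset\Omega$ and (1).

\smallskip
{\bf Claim 1:} Let $z,z'$ be triples on segments, with $\sigma(z')-\sigma(z)=h\in H$. Then $z_i'-z_i=h_i$ for $i=1,2,3$. Moreover, there is an old vertex $v$ such that each of the two segments is assigned to $v$ or to an edge at $v$.

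\begin{proof}
Write $z=[a,a,a]+g$ and $z'=[a',a',a']+g'$ as above. Then $c=a'-a$ belongs to $w^{-1}(H+\Phi_k-\Phi_k)$ and is within $2\eps$ of $C'-C'$. Hence $c\in C'-C'\subset(C-C)+\Lambda$. Now \eqref{generic}, applied to
$$\sum_{i=1}^3(\kappa^{ik}c+g_i'-g_i-h_i)u_i=0,$$
gives the first statement.

Every segment has two constant entries, so some entry $i$ is constant on both segments. The constant values are $\kappa^{ik}v$ and $\kappa^{ik}v'$, where each of $v,v'$ is the old vertex, or an endpoint of the old edge, to which the segment is assigned. Thus $\kappa^{ik}(v'-v)=h_i$. Since $|v'-v|\le\operatorname{diam}C'+2$, the choice of $k(H)$ forces $h_i=0$, and so $v=v'$.
\end{proof}

Taking $h=0$ shows that $\sigma$ is injective on the union of the segments.

\smallskip
{\bf Claim 2:} Two distinct segments meet only if they are assigned to an old edge and one of its endpoints. In that case they meet only in their common end.

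\begin{proof}
The segments of two distinct vertices differ in the second entry, which is constant on both. The segments of two distinct edges differ in the first or the third entry. Suppose that the segment of $x$ meets that of $x'y$. The third entry gives $x=x'$, and then the second entry shows that the common triple is $[y,x,x]$. Suppose that the segment of $y$ meets that of $xy'$. The first entry gives $y=y'$, and the common triple is $[y,y,x]$.
\end{proof}

So $V$ is a line system with steps in $\pm T$, whose lines are subdivisions of the old lines. An orientation of almost all of its lines would orient almost all old lines, by the directions of the edge segments. Hence $V$ is not orientable. The segments have bounded length, so Claim~1 gives (3). Finally, $V^t$ is a finite union of sets $wZ+\gamma$, where $\gamma\in\Gamma$ and $Z$ is as in Proposition~\ref{master}(3). These are tame because $w(C'+E)+\Gamma\subset\Gamma+wC$.
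\end{proof}

We will use many translates of these systems at once. The next lemma shows that a single affine map cannot join many of them to each other.

\begin{lemma}\label{position}
Fix $k,q\ge1$. For almost every $(t_1,\dots,t_q)\in(\R^n)^q$ the following holds. For every $s\in\Aff$ there are fewer than $6(n+1)$ indices $a$ such that $s(t_a+\Sigma_k)$ meets $t_b+\Sigma_k$ for some $b\ne a$.
\end{lemma}

\begin{proof}
Let $m=2(n+1)$. Suppose that for some $s$ there are $3m$ such indices, and choose a suitable $b(a)$ for each. The graph with edges $\{a,b(a)\}$ is $3$-colorable, since each of its components has at most one cycle. So there is a set $J$ of $m$ such indices with $b(J)\cap J=\emptyset$. For $a\in J$ we have
$$t_a=s^{-1}(t_{b(a)}+c_a)-c_a'\qquad\text{for some } c_a,c_a'\in\Sigma_k.$$
Fix $J$, the map $b$, and the vectors $t_j$ with $j\notin J$. As $s,c_a,c_a'$ vary, the tuples $(t_a)_{a\in J}$ of this form make up a set of Hausdorff dimension at most
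$$n^2+n+2m\delta<(n+1)^2\le nm.$$
This is a nullset in $(\R^n)^J$. There are finitely many choices of $J$ and $b$, so Fubini's theorem finishes the proof.
\end{proof}

\begin{pro}\label{global}
There is a line system $V\subset\Omega$ with steps in $\pm T$, with every $V^t$ tame, and with the following property. For every finite $S\subset\Aff$ there is a non-orientable Borel union of lines $W\subseteq V$ such that whenever $z\in W$, $s\in S$ and $s(z)\in V$, the vertex $s(z)$ lies on the line of $z$, at bounded distance from $z$.
\end{pro}

\begin{proof}
Let $O_k$ be the open subset of $\Aff$ obtained by removing the translations by elements of $\Sigma_k-\Sigma_k$. Fix an increasing sequence of nonempty compact sets with union $O_k$. A {\it task} is a quadruple $(H,k,\mathcal K,m)$, where $H\subset\Delta$ is finite, $0\in H$, $k\ge k(H)$, $\mathcal K$ is a member of the sequence for $O_k$, and $m\ge1$. There are countably many tasks. By Lemma~\ref{diff}, an element of $\Aff\setminus\Delta$ lies in $O_k$ for all large $k$. So every finite subset of $\Aff$ is contained in $H\cup\{s_1,\dots,s_m\}$ for some task and some $s_1,\dots,s_m\in\mathcal K$.

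We treat the tasks one by one, adding finitely many line systems for each. At the start of step $i$ we have a number $\eps_i>0$ and a compact set $Z_i\subseteq\Omega\cup\Theta$ that contains $\Sigma^*$ and all systems added so far. Initially $\eps_1=1$ and $Z_1=\Sigma^*$.

Let $(H,k,\mathcal K,m)$ be the current task, and write $\Sigma=\Sigma_k$. Call $t\in\R^n$ {\it good} for $\mathbf s=(s_1,\dots,s_m)\in\mathcal K^m$ if
\begin{itemize}
\item $s(t+\Sigma)$ misses $Z_i$ for every $s\in H\cup\{s_1,\dots,s_m\}$, and
\item $s(t+\Sigma)$ misses $t+\Sigma$ for every $s\in\{s_1,\dots,s_m\}$.
\end{itemize}
This is an open condition on $(\mathbf s,t)$. We check that the good vectors are dense for every $\mathbf s$. The first condition fails on a nowhere dense set by Lemma~\ref{omega}. If $s\in\mathcal K$ is a translation, the second condition always holds, by the definition of $O_k$. If $s$ has linear part $L\ne\mathrm{Id}$, it fails exactly when
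$$(\mathrm{Id}-L)t\in s(0)+L\Sigma-\Sigma.$$
Some coordinate of the left side is a nonzero linear function of $t$. The same coordinate of the right side ranges over a compact nullset, since $2\delta<1$. So these $t$ form a nowhere dense set as well.

By the compactness of $\mathcal K^m$ there are finitely many open balls inside $\{|t|<\eps_i/2\}$ such that every $\mathbf s$ has a ball all of whose points are good for it. We may assume that every ball arises in this way. Choose $6(n+1)(m+|H|)$ points in each ball, and list all of them as $t_1,\dots,t_q$. We choose them so that Lemma~\ref{position} applies and the sets $P_a=t_a+\Sigma$ are pairwise disjoint; almost every choice works. Since $0\in H$, every $P_a$ misses $Z_i$. For a given $\mathbf s$, Lemma~\ref{position} shows that the at most $m+|H|$ maps involved cannot rule out all the chosen points of its ball. Thus:

\smallskip
\noindent$(*)$ The sets $Z_i,P_1,\dots,P_q$ are pairwise disjoint. For every $\mathbf s\in\mathcal K^m$ there is an index $a$ such that $s(P_a)$ misses $Z_i$ and all $P_b$ with $b\ne a$ whenever $s\in H\cup\{s_1,\dots,s_m\}$, and also misses $P_a$ whenever $s\in\{s_1,\dots,s_m\}$.

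\smallskip
Using the compactness of $\mathcal K^m$ again, choose $0<\eta<\eps_i/4$ so that $(*)$ remains true when $Z_i,P_1,\dots,P_q$ are replaced by their closed $2\eta$-neighborhoods. Let $V'$ be given by Proposition~\ref{separated} for $H,k,\eta$. Choose $t_a'\in\Delta^n$ within $\eta$ of $t_a$, and add the systems
$$V_a=t_a'+V'\subset\Omega\qquad(1\le a\le q).$$
Each $V_a$ lies within $2\eta$ of $P_a$, and hence within $\eps_i$ of $\Sigma^*$. Put $\eps_{i+1}=\eta$ and $Z_{i+1}=Z_i\cup\bigcup_a\overline{V_a}$. This is a compact subset of $\Omega\cup\Theta$, since the $V_a$ are tame. Step $i$ is complete.

Let $V$ be the union of all the systems added. Those added before step $i$ lie in $Z_i$, and those added after step $i$ lie within $\eps_{i+1}$ of $\Sigma^*\subseteq Z_i$. By $(*)$ the systems are therefore pairwise disjoint. Given $S$, take a task and a tuple $\mathbf s$ with $S\subseteq H\cup\{s_1,\dots,s_m\}$, and let $W=V_a$ for the index $a$ in $(*)$. The images of $W$ under $s_1,\dots,s_m$ miss $V$. Its images under $H$ miss $V\setminus W$, and inside $W$ we can apply Proposition~\ref{separated}(3). So $W$ is as required.

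It remains to see that $V^t$ is tame. The part of $V^t$ added in step $i$ is tame, so its missing limit points lie in a compact subset of $\Theta$, which we may take within $\eps_i$ of $\Sigma^*$. Since $\eps_i\to0$, the union of these compact sets and $\Sigma^*$ is a compact subset of $\Theta$. It contains $\overline{V^t}\setminus V^t$.
\end{proof}

We are ready to prove Theorem~\ref{main}. Take $V$ from Proposition~\ref{global}. Choose $b_t\in\Gamma$ for $t\in T$, one of them zero, such that the sets $V+b_t$ are pairwise disjoint. Represent the edge $\{z,z+t\}$ by the point $z+b_t$. This identifies the set of edges with
$$B'=\bigcup_{t\in T}(V^t+b_t)\subset\Omega.$$
Both $V$ and $B'$ are tame, so there is a compact set $P\subset\Theta$ for which
$$A=V\cup P\qquad\text{and}\qquad B=B'\cup P$$
are compact. The set $P$ is null and is disjoint from $V$ and $B'$.

Using the axiom of choice, give every line a direction, and map every vertex to the edge leaving it. Together with the identity on $P$, this is a bijection from $A$ to $B$ that uses only the $36$ translations $b_t$ and $b_t-t$, where $t\in T$. This proves (1). Every vertex has two edges and every edge has two endpoints. Hence two copies of $V$ and two copies of $B'$ are both in Borel bijection with the set of incident vertex-edge pairs, and the composite bijection uses finitely many translations. This proves (3).

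Suppose that (2) fails. Then there are $s_1,\dots,s_l\in\Aff$ and a measure preserving Borel injection $f$ from a conull subset of $V$ into $B'$, with $f(z)\in\{s_1(z),\dots,s_l(z)\}$. Let $S$ consist of the maps $z\mapsto s_i(z)-b_t$, and let $W$ be given by Proposition~\ref{global}. If $z\in W$ and $f(z)$ represents the edge $\{z',z'+t\}$, where $t\in T$, then $z'=s(z)$ for some $s\in S$. So this edge lies on the line of $z$, at bounded distance from $z$. The edges of $W$ are represented by a set of measure
$$\sum_{t\in T}\lambda(W^t)=\frac12\sum_{t\in T}\big(\lambda(W^t)+\lambda(W^{-t})\big)=\lambda(W).$$
Thus $f$ maps almost all vertices of $W$ onto almost all edges of $W$. The lines that contain a vertex outside the domain or an edge outside the range form a nullset. After deleting them, Lemma~\ref{flow} shows that $W$ is orientable. This contradiction completes the proof of Theorem~\ref{main}.

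\begin{proof}[Proof of Proposition~\ref{interior}]
We use three facts from \cite[Theorem~1.1 and Section~2]{BKS} about a locally finite hyperfinite bipartite graphing. If it has a perfect matching, then it has a measurable perfect fractional matching. If its balls grow superlinearly, then it is one-ended. If it is one-ended and has an everywhere positive measurable perfect fractional matching, then it has a measurable perfect matching. All three conclusions hold up to a nullset.

Let $A$ and $B$ be equidecomposable by a finite set $S$ of isometries generating an amenable group, and let $Q\subseteq A$ be a cube. Choose a finite symmetric set $S'$ of translations that moves every point of $A$ into $Q$ and contains the identity and three small rationally independent vectors parallel to the first axis. The graph defined by $S'$ on $A$ has at least quadratic growth, as one sees by ordering the steps as in Lemma~\ref{conn}. The group $G=\langle S\cup S'\rangle$ is amenable, because its translations form an abelian normal subgroup and the quotient is an image of $\langle S\rangle$. So its orbit relation is hyperfinite almost everywhere \cite{OW}. We work on a conull $G$-invariant Borel set on which $A$ and $B$ are Borel.

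Let $\varphi$ be a measurable perfect fractional matching of the bipartite graph that $S$ defines between $A$ and $B$. For distinct $x,x'\in A$ let $r(x,x')=1/|S'|$ if $x'-x\in S'$, and $r(x,x')=0$ otherwise. Define $r(x,x)>0$ so that $\sum_{x'}r(x,x')=1$. Since $r$ is symmetric,
$$\psi(x,y)=\sum_{x'\in A}r(x,x')\varphi(x',y)$$
is again a measurable perfect fractional matching. Its support is a hyperfinite graphing whose edges come from finitely many elements of $G$. In this graphing any two $S'$-adjacent points of $A$ have a common neighbor, so the growth is superlinear. Hence it has a measurable perfect matching outside a $G$-invariant nullset. On that nullset we use the original equidecomposition.
\end{proof}

\end{document}
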